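\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\title[Euclidean Minima of Primitive Number Fields]{Euclidean Minima of Primitive Number Fields of Arbitrary Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field of degree $n$ with $s$ complex places and no subfields other than $\Q$ and $K$. We prove that the Euclidean minimum of an order of discriminant $D$ in $K$ is $O_{n,\epsilon}\big(|D|^{(n-1)/(2n-2-s)+\epsilon}\big)$, and that this exponent is best possible in every signature with $s\ge1$. For $s\geq2$ and $n\ge 5$ it improves the exponents of Davenport and Swinnerton-Dyer. The extremal orders are explicit, and under the $abc$ conjecture they may be replaced by maximal orders. The proof follows the rational flag which keeps a point of a compact torus orbit in the cusp.
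\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n=r+2s$, with $r$ real and $s$ complex places, and let $E=K\otimes\R=\R^r\times\mathbb C^s$. For $x\in E$ put $N(x)=\prod_{j\le r}|x_j|\prod_{j>r}|x_j|^2$. The inhomogeneous minimum of a lattice $\Lambda\subset E$ is
\[
M(\Lambda)=\sup_{\xi\in E}\ \inf_{x\in\Lambda}N(\xi-x).
\]
When $\Lambda$ is the ring of integers we write $M(K)$ and call it the Euclidean minimum. It measures how far $K$ is from having a division algorithm for the norm; see the survey \cite{Lem}.

The group $T$ of vectors in $E$ with positive coordinates and $N=1$ acts on lattices and preserves $M$. To bound $M$ one looks for a point of the orbit which is not far out in the cusp of the space of lattices. If $K$ is totally real, then $\dim T=n-1$ is the rational rank of $\mathrm{SL}_n$, and every orbit meets a fixed compact set. Accordingly $M(K)\ll|D_K|^{1/2}$, and Minkowski's conjecture concerns only the constant. Each complex place lowers $\dim T$ by one, and then a whole orbit may stay in the cusp. For example, $M(K)\asymp|D_K|$ for imaginary quadratic fields.

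This leads to two questions. \textbf{What replaces the exponent $1/2$ in a given signature? How deep in the cusp can a compact $T$-orbit lie?}

Davenport \cite{Dav52} proved $M(K)\ll|D_K|^{n/(2r+2s)}$. For complex cubic fields Swinnerton-Dyer \cite{SD} found the best exponent, $2/3$. Davenport and Swinnerton-Dyer \cite{DSD} obtained the exponent
\begin{equation}\label{eq:DSD}
\max\left\{\frac{n-1}{2r+2s},\ \frac{r+s}{2r+s}\right\}
\end{equation}
in general, and $3/4$ for totally complex quartic fields with no real quadratic subfield. Bounds with explicit constants were given by Bayer-Fluckiger \cite{Bay} and by Bayer-Fluckiger, Borello and Jossen \cite{BBJ}. As far as we know, these exponents have not been improved, and the true exponent was unknown for $s\ge2$, $n\ge5$. Note that \eqref{eq:DSD} equals $1$ for totally complex fields.

We answer both questions for primitive fields. The method comes from Tamam's study of divergent trajectories \cite{Tam}. There, each point of a torus orbit in the cusp is labelled by a rational parabolic subgroup, the reason for its being in the cusp. The reason is constant on connected regions \cite[\S4]{Tam}, and its size along the torus is governed by coordinates indexed by the Weyl group \cite[Thm.~3.1]{Tam}. We use both principles. The argument in \cite{Tam} is completed by Lebesgue's covering theorem. Our torus is smaller than the rational rank, and we replace that last step by a minimization inside the region of a single reason.

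\subsection{The Main Results}

\begin{defn}
The field $K$ is \textbf{primitive} if its only subfields are $\Q$ and $K$. Given an order $\cO\subset K$, an \textbf{$\cO$-lattice} is a set $a\mathfrak m$, where $a\in E^\times$ and $\mathfrak m\subset K$ is a non-zero finitely generated $\cO$-module. A \textbf{polydisc} is a set $\{x\in E:|x_j|\le\rho_j\text{ for all }j\}$.
\end{defn}

Denote
\[
\theta=\theta(r,s)=\frac{n-1}{2n-2-s}=\frac12+\frac{s}{2(2n-2-s)}.
\]

\begin{thm}\label{thm:upper}
For every $n\ge2$ and $\epsilon>0$ there is $C>0$ with the following property. Let $\cO$ be an order in a primitive field of degree $n$, and let $\Lambda$ be an $\cO$-lattice. Then there is a polydisc $B$ such that $\Lambda+B=E$ and
\[
\vol(B)\le C\covol(\Lambda)\,|\disc\cO|^{\theta-1/2+\epsilon}.
\]
In particular $M(\cO)\le C|\disc\cO|^{\theta+\epsilon}$ and $M(K)\le C|D_K|^{\theta+\epsilon}$.
\end{thm}

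The second result shows that $\theta$ cannot be lowered.

\begin{thm}\label{thm:lower}
Let $r\ge0$ and $s\ge1$. There are $c>0$ and orders $\cO$ of arbitrarily large discriminant, in primitive fields of signature $(r,s)$, such that
\[
M(\cO)\ge c\,|\disc\cO|^{\theta}.
\]
If the $abc$ conjecture holds, these orders may be taken to be maximal.
\end{thm}

\begin{rem}
The exponent $\theta$ agrees with \eqref{eq:DSD} for $s=1$, and is smaller for every $s\ge2$. It equals $3/4$ in signature $(0,2)$, and tends to $2/3$ along totally complex signatures. It is at most $2/3$ whenever $r\ge1$. Thus $M(K)\ll_{n,\epsilon}|D_K|^{2/3+\epsilon}$ for all fields of odd prime degree.
\end{rem}

\begin{rem}
Some condition on subfields is necessary. Fix a totally real field $F$, and let $K=F(\sqrt{-d})$ for large primes $d\equiv3\pmod4$. Then $\cO_K=\cO_F[\omega]$ with $\omega=(1+\sqrt{-d})/2$. Looking at the imaginary parts of $\omega/2-x$ gives $M(K)\gg d^{n/2}\asymp|D_K|$. We do not determine the exponent for the remaining imprimitive fields. Our proof also gives no explicit value of $C$.
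\end{rem}

\subsection{Structure}

Theorem \ref{thm:upper} is proved in \S\ref{sec:upper}. We allow ellipses instead of discs at the complex places. There is then always a \emph{balanced} box, one for which all successive minima of $\Lambda$ are roughly $1$, and the task is to find one of small eccentricity. In \S\ref{sec:flags} we show how the flag of short vectors produces balanced boxes, and how a transposition in the Weyl group turns one into another. In \S\ref{sec:region} we construct a compact region of the orbit with a fixed reason. At an optimal point of this region no transposition is available, and this forces the successive minima to be widely spread for a related box. By the linear Kneser theorem, recalled in \S\ref{sec:prelim}, the discriminant must then be large.

Theorem \ref{thm:lower} is proved in \S\ref{sec:lower}, which does not depend on the other sections.

\section{Preliminary Results}\label{sec:prelim}

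\subsection{Exponents and Boxes}

For an $\cO$-lattice $\Lambda$ and $0\ne x\in\Lambda$, the inclusion $\cO x\subset\Lambda$ gives
\begin{equation}\label{eq:norm}
N(x)\ge\covol(\Lambda)/\covol(\cO),\qquad\text{where }\covol(\cO)=2^{-s}|\disc\cO|^{1/2}.
\end{equation}

In \S\S\ref{sec:prelim}--\ref{sec:upper} we fix a signature $(r,s)$ and put $m=r+s$. We also fix a sequence of orders $\cO_\nu$ in primitive fields of this signature, with
\[
g_\nu=\tfrac12\log|\disc\cO_\nu|\to\infty,
\]
a sequence of $\cO_\nu$-lattices $\Lambda_\nu$, and a non-principal ultrafilter on the indices $\nu$. The \textbf{exponent} of a sequence of complex numbers $a=(a_\nu)$ is the limit along the ultrafilter
\[
\lg a=\lim\frac{\log|a_\nu|}{g_\nu}\in[-\infty,\infty].
\]
We have $\lg(a+b)\le\max(\lg a,\lg b)$, with equality if $\lg a\ne\lg b$. Scalars, vectors and subspaces are henceforth sequences, and $\nu$ is suppressed. Statements such as ``$x\in V$'' are meant for almost all $\nu$.

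A \textbf{system of axes} is a real basis $(e_\alpha)_{\alpha\in I}$ of $E$ of the following kind. Each real place contributes its standard vector. Each complex place contributes two vectors $e_\alpha,e_{\bar\alpha}\in\mathbb C$ such that
\[
\lg(te_\alpha+t'e_{\bar\alpha})=\max(\lg t,\lg t')\qquad\text{for all real }t,t'.
\]
Indices are called real or complex accordingly, and $x_\alpha$ denotes the coordinates of $x$.

\begin{defn}
A \textbf{box} is a system of axes together with a vector $p\in\R^I$, independent of $\nu$. It defines the norm $\max_\alpha|x_\alpha|e^{-p_\alpha g}$ on $E$, whose exponent is
\[
\norm x_p=\max_{\alpha}\,(\lg x_\alpha-p_\alpha).
\]
Let $b_1(p)\le\dots\le b_n(p)$ be the exponents of the successive minima of $\Lambda$ for this norm. The box is \textbf{balanced} if all $b_i(p)=0$. Its \textbf{eccentricity} is
\[
h(p)=\sum_{\{\alpha,\bar\alpha\}}|p_\alpha-p_{\bar\alpha}|,
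\]
the sum being over the complex places. It is \textbf{round} if $h(p)=0$.
\end{defn}

For a round box $z$, the function $\norm\cdot_z$ does not depend on the axes. We regard round boxes as points of $\R^m$.

We always scale $\Lambda$ so that the numbers $b_i(0)$ are finite. By \eqref{eq:norm} and Minkowski's second theorem, this holds for instance if $\covol(\Lambda)=1$. Then each $b_i$ is a Lipschitz function of $p$, and Minkowski's second theorem reads
\begin{equation}\label{eq:mink}
\sum_i b_i(p)=\lg\covol(\Lambda)-\sum_\alpha p_\alpha .
\end{equation}

\begin{lem}\label{lem:cover}
If $p$ is balanced, there is a polydisc $B$ with $\Lambda+B=E$ and
\[
\lg\vol(B)\le\lg\covol(\Lambda)+h(p).
\]
\end{lem}

\begin{proof}
The covering radius for the norm of $p$ is at most $n$ times the last minimum, so it has exponent at most $0$. A ball of this radius lies in a polydisc whose radii have exponent $p_\alpha$ at the real places and $\max(p_\alpha,p_{\bar\alpha})$ at the complex places. Its volume has exponent $\sum p_\alpha+h(p)$. Now use \eqref{eq:mink}.
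\end{proof}

For $y\in\bigwedge^kE$ with coordinates $y_J$, put $\norm y_p=\max_J\big(\lg y_J-\sum_{\alpha\in J}p_\alpha\big)$. If $p$ is balanced and $x^1,\dots,x^k\in\Lambda$ are independent, then Minkowski's first theorem in their span gives
\begin{equation}\label{eq:wedge}
\norm{x^1\wedge\dots\wedge x^k}_p\ge0 .
\end{equation}

\begin{lem}\label{lem:major}
Let $p$ be balanced and let $q$ be a box with the same axes. Then for every convex function $f$,
\[
\sum_if(b_i(q))\le\sum_\alpha f(p_\alpha-q_\alpha).
\]
\end{lem}

\begin{proof}
Apply \eqref{eq:wedge} to vectors realizing the first $k$ minima for $q$. For some $J$ with $|J|=k$ we get
\[
b_1(q)+\dots+b_k(q)\ge\norm{x^1\wedge\dots\wedge x^k}_q\ge\sum_{\alpha\in J}(p_\alpha-q_\alpha).
\]
For $k=n$ there is equality, by \eqref{eq:mink}. So $p-q$ majorizes $b(q)$, and the claim is Karamata's inequality.
\end{proof}

\subsection{A Lower Bound for the Discriminant}

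\begin{thm}[Linear Kneser theorem]\label{thm:kneser}\cite{HLX}
Let $U,V$ be non-zero $\Q$-subspaces of a number field $K$, and let $UV$ be the span of their products. Let $H$ be the subfield $\{x\in K:xUV\subset UV\}$. Then $\dim UV\ge\dim U+\dim V-\dim H$.
\end{thm}

In a primitive field this says that $\dim UV\ge\min(n,\dim U+\dim V-1)$. The use of this theorem to compare successive minima appears in the work of Vemulapalli \cite{Vem}. The next lemma is also known \cite{GS}; we include its short proof.

\begin{lem}\label{lem:conv}
Let $A_1,\dots,A_m$ and $B_1,\dots,B_s$ be real numbers with means $\bar A$ and $\bar B$. Then
\[
\sum_{j=2}^{m+s}\ \max_{k+l=j}(A_k+B_l)\ge(m+s-1)(\bar A+\bar B).
\]
\end{lem}

\begin{proof}
There is equality if $m=1$ or $s=1$. Otherwise put $a=A_m-\bar A$ and $b=B_s-\bar B$. The last term of the sum is $A_m+B_s$. Bound the other terms by induction, after deleting either $A_m$ or $B_s$. The two resulting lower bounds exceed the required one by $b-\frac{s-1}{m-1}a$ and by $a-\frac{m-1}{s-1}b$ respectively. One of these is non-negative.
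\end{proof}

\begin{prop}\label{prop:disc}
Assume $s\ge1$. For every box $q$, with $b_i=b_i(q)$,
\[
(n-1)\left(\frac{b_{m+1}+\dots+b_n}{s}-\frac{b_1+\dots+b_m}{m}\right)\le1+h(q).
\]
\end{prop}

\begin{proof}
Let $a_j=|q_\alpha-q_{\bar\alpha}|$ at the $j$-th place, if it is complex. For $u\in E$ let $\mathsf n(u)$ be the maximum of $\lg\operatorname{Re}u_j$ over all places and of $\lg\operatorname{Im}u_j+a_j$ over the complex places. At a complex place, multiplication by $\sqrt{-1}$ increases $\norm\cdot_q$ by at most $a_j$. Hence
\[
\norm{ux}_q\le\mathsf n(u)+\norm x_q .
\]

The function $\mathsf n$ is the exponent of a norm whose unit ball has volume of exponent $-h(q)$. Let $t_0\le\dots\le t_{n-1}$ be the exponents of the minima of $\cO$ for this norm. Then $\sum t_j=1+h(q)$. Also $t_0\ge0$, since $N(u)\ge1$ for $0\ne u\in\cO$.

Multiply vectors realizing the first $j+1$ minima of $\cO$ by vectors realizing the first $i$ minima of $\Lambda$, where $i+j\le n$. The products lie in $\Lambda$, and by Theorem \ref{thm:kneser} they span a space of dimension at least $i+j$. So $b_{i+j}\le b_i+t_j$, and therefore
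\[
\sum_{j=1}^{n-1}\max_i\,(b_{i+j}-b_i)\le1+h(q).
\]
Apply Lemma \ref{lem:conv} with $A_k=-b_{m+1-k}$ and $B_l=b_{m+l}$.
\end{proof}

\section{Flags and the Weyl Group}\label{sec:flags}

Let $q$ be a box, and let $\tau_1<\dots<\tau_d$ be the distinct values among the $b_i(q)$. Let $V_j$ be the span of vectors realizing the minima of exponent at most $\tau_j$, and put $V_0=0$. We call $V_1\subset\dots\subset V_d=E$ the \textbf{flag of $q$}. Its stabilizer is the rational parabolic subgroup responsible for the position in the cusp. By the definition of successive minima,
\begin{equation}\label{eq:flag}
x\in\Lambda\setminus V_{j-1}\quad\Rightarrow\quad\norm x_q\ge\tau_j .
\end{equation}

\begin{defn}
A set $S\subset I$ \textbf{dominates} a subspace $V$ of dimension $|S|$ if
\[
\norm x_q=\max_{\alpha\in S}(\lg x_\alpha-q_\alpha)\qquad\text{for all }x\in V.
\]
A rearrangement $w\in\R^I$ of $(b_1(q),\dots,b_n(q))$ is \textbf{admissible} for $q$ if $S_j=\{\alpha:w_\alpha\le\tau_j\}$ dominates $V_j$ for every $j$.
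\end{defn}

By Cramer's rule, $S$ dominates $V$ if the Pl\"ucker vector $y$ of $V$ attains $\norm y_q$ at the coordinate $S$. So an admissible $w$ is an element of the Weyl group at which the highest weight vectors of the flag all attain their norms. Its existence is the case of $\mathrm{SL}_n$ of \cite[Thm.~3.1]{Tam}, in the simultaneous form of \cite[Cor.~2.2]{ST}. The second assertion below is in substance Davenport's argument in \cite{Dav37}.

\begin{lem}\label{lem:adm}
Every box $q$ has an admissible $w$. For any admissible $w$, the box $q+w$ is balanced.
\end{lem}

\begin{proof}
Put $S_d=I$. Suppose that $S_{j+1}$ dominates $V_{j+1}$. Project $V_j$ to the coordinates in $S_{j+1}$, and let $S_j\subset S_{j+1}$ index a Pl\"ucker coordinate at which the norm of the projection is attained. Then $S_j$ dominates $V_j$. The nested sets $S_j$ determine $w$.

Now let $w$ be admissible and $x\in\Lambda\cap V_j\setminus V_{j-1}$. By \eqref{eq:flag}, some $\alpha\in S_j$ satisfies $\lg x_\alpha-q_\alpha\ge\tau_j\ge w_\alpha$. Hence $b_1(q+w)\ge0$. Since $\sum_ib_i(q+w)=0$ by \eqref{eq:mink}, the box is balanced.
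\end{proof}

For the rest of this section $z$ is a round box, $w$ is admissible for $z$, and $p=z+w$. For $\alpha\in S_j\setminus S_{j-1}$ there is a unique vector in $V_j$ of the form
\[
v_\alpha=e_\alpha+\sum_{\beta:\,w_\beta>w_\alpha}A_{\alpha\beta}e_\beta ,
\]
and domination gives $\lg A_{\alpha\beta}\le z_\beta-z_\alpha$.

\begin{lem}\label{lem:axes}
The axes can be changed so that $w$ remains admissible and $A_{\alpha\bar\alpha}=0$ whenever $w_\alpha<w_{\bar\alpha}$.
\end{lem}

\begin{proof}
For each such $\alpha$ replace $e_\alpha$ by $e_\alpha+A_{\alpha\bar\alpha}e_{\bar\alpha}$. Since $z$ is round, $\lg A_{\alpha\bar\alpha}\le0$, so we obtain a system of axes. The only coordinates which change are the $x_{\bar\alpha}$, which become $x_{\bar\alpha}-A_{\alpha\bar\alpha}x_\alpha$. Any $S_j$ containing $\bar\alpha$ also contains $\alpha$. Hence $S_j$ still dominates $V_j$ and the vectors $v_\gamma$ are unchanged. The new $\bar\alpha$-coordinate of $v_\alpha$ is zero.
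\end{proof}

Consider the boxes $q^\mu=p-\mu w$ for $\mu\ge1$, so that $q^1=z$. Let $\mu_0\in[1,\infty]$ be the supremum of those $\mu$ for which
\begin{equation}\label{eq:compat}
\lg A_{\alpha\beta}\le q^\mu_\beta-q^\mu_\alpha\qquad\text{whenever }w_\alpha<w_\beta .
\end{equation}
The right-hand side decreases with $\mu$, so \eqref{eq:compat} holds for all finite $\mu\in[1,\mu_0]$.

\begin{prop}\label{prop:ray}
Let $\mu\in[1,\mu_0]$ be finite.
\begin{enumerate}
\item The box $q^\mu$ has the same flag as $z$, and $b_i(q^\mu)=\mu b_i(z)$ for all $i$. The vector $\mu w$ is admissible for $q^\mu$.
\item If $\mu=\mu_0$, there are $\alpha,\beta$ with $w_\alpha<w_\beta$ and $A_{\alpha\beta}\ne0$ such that $\mu w^*$ is also admissible for $q^\mu$. Here $w^*$ is obtained from $w$ by exchanging $w_\alpha$ and $w_\beta$.
\end{enumerate}
\end{prop}

Part (2) is a form of the theorem of Gelfand and Serganova \cite{GeS}, that the edges of the moment polytope of a torus orbit in a flag variety are parallel to roots.

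\begin{proof}
Write $q=q^\mu$. Let $\tilde A$ be the unipotent matrix with entries $A_{\alpha\beta}e^{(q_\alpha-q_\beta)g}$ for $w_\alpha<w_\beta$. By \eqref{eq:compat}, the entries of $\tilde A$ and of its inverse have exponent at most $0$. Therefore $S_j$ dominates $V_j$ with respect to $q$, and
\begin{equation}\label{eq:orth}
\Big\lVert\sum t_\alpha v_\alpha\Big\rVert_q=\max_\alpha\,(\lg t_\alpha-q_\alpha).
\end{equation}

Let $x=\sum t_\alpha v_\alpha\in\Lambda\cap V_j\setminus V_{j-1}$. Subtracting a vector of $\Lambda\cap V_{j-1}$ does not change $t_\alpha$ for $\alpha\in S_j\setminus S_{j-1}$. When $j>1$, we can use it to bring the component of $x$ in $V_{j-1}$ to $\norm\cdot_z\le\tau_{j-1}$. So \eqref{eq:flag}, together with \eqref{eq:orth} for $\mu=1$, yields $\alpha\in S_j\setminus S_{j-1}$ with $\lg t_\alpha-z_\alpha\ge\tau_j$. Since $q_\alpha=z_\alpha-(\mu-1)\tau_j$, we get $\norm x_q\ge\mu\tau_j$. Hence $b_i(q)\ge\mu b_i(z)$ for all $i$. By \eqref{eq:mink} the two sides have the same sum, so they are equal, and the flag of $q$ is $(V_j)$. This proves (1).

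If $\mu=\mu_0$, there are pairs with $w_\alpha<w_\beta$ and $\lg\tilde A_{\alpha\beta}=0$. Choose one with $w_\beta-w_\alpha$ minimal. We must show that $S'=(S_j\setminus\{\alpha\})\cup\{\beta\}$ dominates $V_j$ whenever $w_\alpha\le\tau_j<w_\beta$. In the coordinates rescaled by $q$, the ratio of the Pl\"ucker coordinates of $V_j$ at $S'$ and at $S_j$ is, up to sign,
\[
\tilde A_{\alpha\beta}+\sum\pm\tilde A_{\alpha\gamma_1}\tilde A_{\gamma_1\gamma_2}\cdots\tilde A_{\gamma_k\beta}.
\]
The sum is over $k\ge1$ and $\gamma_1,\dots,\gamma_k\in S_j$ with $w_\alpha<w_{\gamma_1}<\dots<w_{\gamma_k}$. By minimality $\lg\tilde A_{\alpha\gamma_1}<0$, so the ratio has exponent $0$. The Pl\"ucker coordinate at $S_j$ has the largest exponent, hence so does the one at $S'$.
\end{proof}

\section{The Region of a Fixed Reason}\label{sec:region}

Assume $s\ge1$ and fix $c>0$. Let
\[
\varphi(t)=\big(|t|-\tfrac c2\big)_+^2,
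\]
and for a vector $w$ write $\varphi(w)=\sum\varphi(w_\alpha)$. The function $\varphi$ is even and convex, and the only intervals on which it is affine are those contained in $[-\frac c2,\frac c2]$. For a round box $z$ put $\Phi(z)=\varphi(b(z))$.

We first move $\Lambda$ along its orbit. For each $\nu$, multiply $\Lambda_\nu$ by an element of $E^\times$ which brings $\sum_i\varphi(g_\nu^{-1}\log\lambda_i)$ within $1/\nu$ of its infimum. Here $\lambda_i$ are the successive minima for the unit polydisc. These infima are bounded, as one sees by scaling to covolume one. After this normalization the $b_i(0)$ are finite, and $\Phi$ attains its minimum $\Phi_0$ at $z=0$. Throughout this section we assume that
\begin{equation}\label{eq:assume}
h(p)>sc\quad\text{for every balanced box }p .
\end{equation}

The \textbf{centre} of a box $p$ is the round box $z(p)$ with coordinates $\frac12(p_\alpha+p_{\bar\alpha})$ for complex $\alpha$, and $p_\alpha+\frac c2$ for real $\alpha$. Put $\hat p=p-z(p)$. Thus $\hat p_{\bar\alpha}=-\hat p_\alpha$ for complex $\alpha$, and $\hat p_\alpha=-\frac c2$ for real $\alpha$. If $p$ is balanced, Lemma \ref{lem:major} gives
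\begin{equation}\label{eq:chain}
\Phi_0\le\Phi(z(p))\le\varphi(\hat p).
\end{equation}

\begin{lem}\label{lem:equal}
\begin{enumerate}
\item If $p$ is balanced and $\varphi(\hat p)=\Phi_0$, then $b(z(p))$ and $\hat p$ have the same entries below $-\frac c2$, with multiplicities.
\item Let $\Phi(z)=\Phi_0$, let $w$ be admissible for $z$, and let $p=z+w$. Then $\varphi(\hat p)=\Phi_0$. Moreover, if $\hat p_\alpha\ne w_\alpha$ then both numbers lie in $[-\frac c2,\frac c2]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\varphi(t)=2\int_{c/2}^\infty\big((t-u)_++(-t-u)_+\big)\,du$. Apply Lemma \ref{lem:major} to each of the two functions in the integrand. Equality in \eqref{eq:chain} then forces
\[
\sum_i\big(-b_i(z(p))-u\big)_+=\sum_\alpha(-\hat p_\alpha-u)_+\qquad\text{for all }u\ge\tfrac c2,
\]
and this gives the claim.

(2) At a complex place write $(w_\alpha,w_{\bar\alpha})=(t+u,t-u)$, so that $\hat p_\alpha=u$. Then $\varphi(u+t)+\varphi(u-t)\ge2\varphi(u)$, with equality only if $t=0$ or $|u|+|t|\le\frac c2$. At a real place $\varphi(w_\alpha)\ge0=\varphi(\hat p_\alpha)$, with equality only if $|w_\alpha|\le\frac c2$. Hence $\varphi(\hat p)\le\varphi(w)=\Phi_0$. By \eqref{eq:chain} equality holds at every place.
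\end{proof}

Apply Lemma \ref{lem:equal} to $z=0$, and let $z_0$ be the centre of the resulting box $p$. By \eqref{eq:assume}, some entry of $\hat p$ is below $-\frac c2$. So $\Phi(z_0)=\Phi_0$ and $b_1(z_0)=-\ell$ for some $\ell>\frac c2$. Fix $x\in\Lambda$ with $\norm x_{z_0}=-\ell$, and define
\[
\cD=\{z\text{ round}\;:\;\Phi(z)=\Phi_0,\ \ b_1(z)=\norm x_z=-\ell\}.
\]
This is the set of optimal points at which the vector $x$ accounts for the position in the cusp.

\begin{lem}\label{lem:compact}
The set $\cD$ is non-empty and compact.
\end{lem}

\begin{proof}
It contains $z_0$ and is closed. By \eqref{eq:norm}, the component of $x$ at every place has finite exponent. So the condition $\norm x_z=-\ell$ bounds each $z_\alpha$ from below. The condition $\Phi(z)=\Phi_0$ bounds $b(z)$, and hence bounds $\sum z_\alpha$ by \eqref{eq:mink}.
\end{proof}

The next proposition shows that the reason does not change under the moves we shall make.

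\begin{prop}\label{prop:persist}
Let $z\in\cD$, let $w$ be admissible for $z$, and put $p=z+w$ and $S=\{\alpha:w_\alpha=-\ell\}$. Let $p'$ be a balanced box with the same axes and with $\varphi(\hat p')=\Phi_0$. Assume that
\begin{enumerate}
\item $p'_\alpha=p_\alpha$ and $\hat p'_\alpha=-\ell$ for $\alpha\in S$;
\item $\lg x_\alpha<p'_\alpha$ and $\hat p'_\alpha>-\ell$ for $\alpha\notin S$.
\end{enumerate}
Then $z(p')\in\cD$.
\end{prop}

\begin{proof}
Put $z'=z(p')$ and $k=|S|$. By \eqref{eq:chain} and Lemma \ref{lem:equal}(1), we have $\Phi(z')=\Phi_0$ and $b_1(z')=\dots=b_k(z')=-\ell$. Choose independent $x^1,\dots,x^k\in\Lambda$ with $\norm{x^i}_{z'}=-\ell$. Then $\lg x^i_\alpha\le p'_\alpha-\hat p'_\alpha-\ell$. This is at most $p'_\alpha$, and strictly less for $\alpha\notin S$. The coordinates of $x$ obey the same two bounds, by (2) and because $\lg x_\alpha\le z_\alpha-\ell=p'_\alpha$ for $\alpha\in S$.

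Every coordinate of $x\wedge x^1\wedge\dots\wedge x^k$ involves an index outside $S$. So this vector has $\norm\cdot_{p'}<0$, and by \eqref{eq:wedge} it vanishes. Thus $x=\sum t_ix^i$. By \eqref{eq:wedge} again, the coordinate of $x^1\wedge\dots\wedge x^k$ at $S$ has exponent $\sum_{\alpha\in S}p'_\alpha$, since all its other coordinates are too small. Cramer's rule now gives $\lg t_i\le0$. Hence $\norm x_{z'}\le-\ell=b_1(z')$, and $z'\in\cD$.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

The bounds for $M$ follow from the first assertion, since $N\le\vol(B)$ on a polydisc $B$. Suppose that the first assertion fails for some $n$ and $\epsilon$. Take a sequence of counterexamples of a fixed signature with $C\to\infty$. There are finitely many orders of bounded discriminant, and each has finitely many lattices up to multiplication by $E^\times$. So we may assume $g_\nu\to\infty$, as in \S\ref{sec:prelim}. By Lemma \ref{lem:cover}, every balanced box satisfies
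\[
h(p)\ge\frac{s}{2n-2-s}+2\epsilon .
\]
This remains true after $\Lambda$ is multiplied by elements of $E^\times$. Balanced boxes exist by Lemma \ref{lem:adm}, so $s\ge1$. We may therefore choose
\begin{equation}\label{eq:c}
c>\frac1{2n-2-s}
\end{equation}
for which \eqref{eq:assume} holds. We use the normalization and the notation of \S\ref{sec:region}.

For round boxes $y$ define
\[
G(y)=\sum_ib_i(y)^2-c\sum_{\alpha\text{ real}}y_\alpha .
\]
The linear term rewards long sides at the real places. Because of it we minimize $G$ only over the compact set $\cD$. For a balanced box $p$, Lemma \ref{lem:major} gives
\[
G(y)\le G_p(y):=\sum_\alpha(p_\alpha-y_\alpha)^2-c\sum_{\alpha\text{ real}}y_\alpha .
\]
The unique minimum of $G_p$ among round boxes is at $z(p)$.

Let $z$ minimize $G$ on $\cD$. Choose $w$ admissible for $z$, with axes as in Lemma \ref{lem:axes}. Put $p=z+w$ and $S=\{\alpha:w_\alpha=-\ell\}$. Note that $G(z)=G_p(z)$.

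We first claim that
\begin{equation}\label{eq:centred}
z=z(p),\qquad\text{that is,}\qquad w=\hat p .
\end{equation}
For $\alpha\notin S$ we have $\lg x_\alpha\le z_\alpha-\ell<p_\alpha$. Together with Lemma \ref{lem:equal}(2), this shows that Proposition \ref{prop:persist} applies with $p'=p$. So $z(p)\in\cD$, and
\[
G_p(z)=G(z)\le G(z(p))\le G_p(z(p)).
\]
This proves \eqref{eq:centred}.

Next we claim that, in the notation of \S\ref{sec:flags},
\begin{equation}\label{eq:two}
\mu_0\ge2 .
\end{equation}
Assume that $\mu=\mu_0<2$. Let $\alpha,\beta,w^*$ be as in Proposition \ref{prop:ray}(2), and put $\delta=w_\beta-w_\alpha>0$ and $v=\mu\delta$. By Lemma \ref{lem:adm} the box $p'=q^\mu+\mu w^*$ is balanced. It is obtained from $p$ by adding $v$ to $p_\alpha$ and subtracting $v$ from $p_\beta$.

The indices $\alpha,\beta$ belong to different places, by Lemma \ref{lem:axes}. They are not both real, since $w=-\frac c2$ at all real indices. If $\alpha$ is complex then $\hat p'_\alpha=w_\alpha+\frac v2$, and if $\beta$ is complex then $\hat p'_\beta=w_\beta-\frac v2$. The conjugate entries are the negatives of these, and all other entries of $\hat p'$ agree with $w$. Since $0<\frac v2<\delta$, both $w_\alpha+\frac v2$ and $w_\beta-\frac v2$ lie strictly between $w_\alpha$ and $w_\beta$.

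It follows that $\varphi(\hat p')\le\varphi(w)=\Phi_0$, with equality only if
\begin{equation}\label{eq:small}
[w_\alpha,w_\beta]\subset[-\tfrac c2,\tfrac c2].
\end{equation}
When both indices are complex, this is the convexity of $\varphi$. When one is real, the other entry moves towards $-\frac c2$ without reaching it. This does not increase its value under $\varphi$, and decreases that value if it was positive. By \eqref{eq:chain}, equality holds, and hence so does \eqref{eq:small}.

In particular the places of $\alpha$ and $\beta$ contain no index of $S$, and the conditions on $\hat p'$ in Proposition \ref{prop:persist} hold, as does $p'=p$ on $S$. Further, $x\in V_1$ by \eqref{eq:flag}, and $S$ dominates $V_1$ for both $z$ and $q^\mu$. So $\norm x_{q^\mu}=-\mu\ell$, and for $\gamma\notin S$,
\[
\lg x_\gamma\le q^\mu_\gamma-\mu\ell<q^\mu_\gamma+\mu w^*_\gamma=p'_\gamma .
\]
Proposition \ref{prop:persist} now gives $z(p')\in\cD$. On the other hand, a direct computation gives
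\[
G_{p'}(z(p'))-G_p(z(p))=
\begin{cases}
v(v-2\delta)&\text{if $\alpha$ and $\beta$ are complex,}\\
v(\frac v2-2\delta)&\text{if one of them is real.}
\end{cases}
\]
Both values are negative, so $G(z(p'))<G(z)$. This contradicts the choice of $z$ and proves \eqref{eq:two}.

Finally, consider the box $q=p-2w=z-w$. Let $a_1,\dots,a_s$ be the numbers $|p_\alpha-p_{\bar\alpha}|$, and let $h=h(p)$ be their sum. Then $h(q)=h$. By \eqref{eq:centred}, \eqref{eq:two} and Proposition \ref{prop:ray}(1), the numbers $b_i(q)$ are
\[
a_1,\dots,a_s,\qquad -a_1,\dots,-a_s,\qquad\text{and }-c\text{ repeated $r$ times}.
\]
The $s$ largest are $a_1,\dots,a_s$. So Proposition \ref{prop:disc} gives
\[
1\ge(n-1)\left(\frac hs+\frac{h+rc}{m}\right)-h .
\]
The right-hand side increases with $h$, and $h>sc$ by \eqref{eq:assume}. Therefore
\[
1\ge2(n-1)c-sc,
\]
which contradicts \eqref{eq:c}. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

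We use polynomials of the type introduced by Ankeny, Brauer and Chowla \cite{ABC}, with double roots allowed. Put $m=r+s$. Let $\kappa=1$ if $r\ge1$, and $\kappa=2$ if $r=0$. Let $d_1\le\dots\le d_{m-1}$ be the elements of $\{1,2\}$, with repetitions, determined by $\sum d_k=n-\kappa$. For an even integer $L>0$ define
\[
P(X)=\prod_{k=1}^{m-1}(X-kL)^{d_k},\qquad F_t(X)=(X^\kappa+t)P(X)+1 .
\]

\begin{lem}\label{lem:galois}
If $L$ is large, then $F_t$ has Galois group $S_n$ over $\Q(t)$, and its discriminant has $2n-2-s$ distinct zeros as a polynomial in $t$.
\end{lem}

\begin{proof}
The equation $F_t(X)=0$ says that $t=\psi(X)$, where $\psi=-X^\kappa-1/P$ has degree $n$. The poles of $\psi$ contribute $s$ to its total ramification $2n-2$. After the substitution $X=LY$, the function $L^{-\kappa}\psi$ becomes $-Y^\kappa-\eta/P_0(Y)$, where $P_0=\prod(Y-k)^{d_k}$ and $\eta=L^{-n}$.

Write $P_0(k+\delta)\sim A_k\delta^{d_k}$. As $\eta\to0$ there are $d_k+1$ critical points $k+\delta$ near $k$, given asymptotically by the distinct solutions of
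\[
\kappa k^{\kappa-1}A_k\delta^{d_k+1}=\eta d_k .
\]
The corresponding critical values are
\[
-k^\kappa-\kappa k^{\kappa-1}(1+1/d_k)\,\delta\,(1+o(1)).
\]
If $\kappa=2$ there is one more critical point, near $0$, with critical value near $0$. For large $L$ these values are distinct, and there are $\sum(d_k+1)+\kappa-1=2n-2-s$ of them.

This accounts for all the ramification, so each finite branch point has a transposition as its monodromy. These transpositions generate the monodromy group. It is transitive, and is therefore $S_n$.
\end{proof}

Fix such an $L$. By Hilbert's irreducibility theorem \cite[Ch.~3]{Ser}, $F_t$ has Galois group $S_n$ over $\Q$ for all positive integers $t$ outside a set of density zero. Let $t$ be a large even integer outside this set. Let $\zeta$ be a root of $F_t$, and put $K=\Q(\zeta)$ and $\cO=\Z[\zeta]$. Then $K$ is primitive. Implied constants below do not depend on $t$.

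Near $kL$ the polynomial $F_t$ has $d_k$ roots, at distance $\asymp t^{-1/d_k}$ from $kL$. If $d_k=2$ they are not real, because $P\ge0$ near $kL$, and their mutual distance is $\asymp t^{-1/2}$. The remaining $\kappa$ roots satisfy $X^\kappa\sim-t$. So $K$ has signature $(r,s)$, with one place for each $k\geq1$ and one further place, which we number $0$. Let $|\cdot|_k$ be the corresponding absolute values, squared at the complex places. For $k,k'\ge1$ with $k'\ne k$,
\begin{equation}\label{eq:sizes}
|\zeta-kL|_k\asymp t^{-1},\quad|\zeta-k'L|_k\asymp1,\quad|F_t'(\zeta)|_k\asymp t,\quad|F_t'(\zeta)|_0\asymp t^{n-1}.
\end{equation}
In particular
\begin{equation}\label{eq:discsize}
|\disc\cO|\asymp t^{(m-1)+(n-1)}=t^{2n-2-s}.
\end{equation}

For $\gamma\in\cO$ let $\Lambda(\gamma)\in\Z$ be the coefficient of $\zeta^{n-1}$ in $\gamma$. By Euler's formula, $\Lambda(\gamma)=\operatorname{Tr}(\gamma/F_t'(\zeta))$.

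\begin{lem}\label{lem:smallnorm}
There is $c_0>0$, independent of $t$, with the following property. If $\gamma\in\cO$ and $0<N(\gamma)\le c_0t^{n-1}$, then $\Lambda(u\gamma)=0$ for some $u\in\cO^\times$.
\end{lem}

\begin{proof}
The elements $\zeta-kL$ are units, since $(\zeta^\kappa+t)P(\zeta)=-1$. By \eqref{eq:sizes}, the logarithms of their absolute values at the places $1,\dots,m-1$ form the matrix $-(\log t)\,\mathrm{Id}+O(1)$. So the lattice they generate in $\R^{m-1}$ has a fundamental domain inside a cube of side $\log t+O(1)$. Hence there is $c_1>0$ such that for every $\delta>0$ some unit $u$ satisfies
\[
c_1\delta\le|u\gamma|_k\le\delta t\qquad(1\le k\le m-1).
\]
Then $|u\gamma|_0\le(c_1\delta)^{1-m}c_0t^{n-1}$. Choose first $\delta$ and then $c_0$ small. By \eqref{eq:sizes}, every conjugate of $u\gamma/F_t'(\zeta)$ then has modulus less than $1/n$. Its trace is an integer, so it is zero.
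\end{proof}

Since $L$ and $t$ are even, $F_t(1)$ is even. So $F_t\equiv(X-1)H\pmod2$ for a monic $H\in\Z[X]$ of degree $n-1$. The map $\zeta\mapsto1$ is a ring homomorphism $\cO\to\Z/2\Z$, and it sends units to $1$. As $(\zeta-1)H(\zeta)\in2\cO$, every unit $u$ satisfies $uH(\zeta)\equiv H(\zeta)\pmod{2\cO}$.

It follows that $\Lambda(u\gamma)$ is odd for all $\gamma\in H(\zeta)+2\cO$ and all units $u$. By Lemma \ref{lem:smallnorm}, every such $\gamma$ has $N(\gamma)>c_0t^{n-1}$. Taking $\xi=H(\zeta)/2$ and using \eqref{eq:discsize}, we get
\[
M(\cO)\ge2^{-n}c_0t^{n-1}\gg|\disc\cO|^{\theta}.
\]
This proves the first assertion.

For the second, Lemma \ref{lem:galois} and \eqref{eq:discsize} show that $\disc F_t$ has no repeated roots as a polynomial in $t$. Granville \cite{Gra} proved that, under the $abc$ conjecture, an integer polynomial without repeated roots takes values equal to a fixed integer times a squarefree integer on a set of positive density. Apply this to $\disc F_{2t}$. For infinitely many of our $t$, the index $J=[\cO_K:\cO]$ is then bounded. Since $\cO_K\subset J^{-1}\cO$, we obtain
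\[
M(K)\ge J^{-n}M(\cO)\gg|D_K|^\theta .
\]
\qed

\end{document}
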